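\documentclass[12pt,oneside]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\tY{\widetilde Y}
\def\id{\operatorname{id}}
\def\vol{\operatorname{vol}}
\def\Diff{\operatorname{Diff}}
\def\Rot{\operatorname{Rot}}
\def\Lip{\operatorname{Lip}}
\def\diam{\operatorname{diam}}
\def\irr{\operatorname{irr}}
\def\dv{\operatorname{div}}

\title{A stably Kolmogorov diffeomorphism that is not Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

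\begin{document}
\maketitle

\begin{abstract}
We construct a real-analytic volume preserving diffeomorphism of a closed seven-dimensional manifold that is not Bernoulli, and not even loosely Bernoulli, although every volume preserving $C^2$ diffeomorphism in a $C^1$ neighborhood of it has the Kolmogorov property.

The example is a skew product with zero drift over a hyperbolic toral automorphism, with an Anosov action of $\R^2$ in the fiber. With an Anosov flow in the fiber, the same construction is never stably ergodic.
\end{abstract}

\tableofcontents

\section{Introduction}

Ergodicity, the Kolmogorov property ($K$-property) and the Bernoulli property are increasingly strong forms of randomness. A volume preserving $C^2$ Anosov diffeomorphism has all three, and keeps them under perturbation. Grayson, Pugh and Shub \cite{GPS94} found the first stably ergodic diffeomorphism that is not Anosov. The resulting program \cite{PS00} led to the criterion of Burns and Wilkinson \cite{BW10}, which gives the $K$-property for a large class of partially hyperbolic systems. It does not give the Bernoulli property.

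For individual smooth systems these two properties are different. Katok \cite{Kat80} constructed the first smooth $K$-automorphisms that are not Bernoulli. Rudolph \cite{Rud88} obtained smooth versions of Kalikow's $T,T^{-1}$ transformation \cite{Kal82}. Later examples are due to Kanigowski, Rodriguez Hertz and Vinhage \cite{KRHV18} in dimension four, and to Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN22} with arbitrarily fast polynomial mixing. None of these examples is known to be stably ergodic.

Robust randomness, in contrast, has tended to come with the Bernoulli property. Bernoulli maps contain a $C^1$ open and dense set of conservative partially hyperbolic diffeomorphisms \cite{BMVW04,ACW21}. The stably Kolmogorov compact group extensions of Anosov maps \cite{BW99} are Bernoulli by \cite{Rud78}. The stably ergodic toral automorphisms of \cite{RH05,AU26} are Bernoulli by \cite{Kaz71}. This leaves the following question, which to our knowledge has remained open: \emph{is every stably Kolmogorov diffeomorphism Bernoulli?}

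We show that the answer is no, even for real-analytic maps.

\subsection{Main results}

\begin{definition}
A volume preserving $C^2$ diffeomorphism is \textbf{stably Kolmogorov} if every volume preserving $C^2$ diffeomorphism in some $C^1$ neighborhood of it has the $K$-property.
\end{definition}

We first describe the fiber. Fix $k\ge2$ and a totally real number field of degree $k+1$, and embed its ring of integers as a lattice $\Gamma\subset\R^{k+1}$. By Dirichlet's theorem, the totally positive units form a copy of $\Z^k$. The unit $n\in\Z^k$ acts by a matrix
$$e^{\chi(n)}=\operatorname{diag}\big(e^{\chi_1(n)},\dots,e^{\chi_{k+1}(n)}\big),$$
where the $\chi_i$ are linear forms on $\R^k$ whose only relation is $\sum\chi_i=0$. Let $Y$ be the quotient of $\tY=\R^k\times\R^{k+1}$ by the deck maps
$$(t,z)\mapsto(t,z+\gamma),\quad\gamma\in\Gamma,\qquad\qquad D_n(t,z)=(t-n,e^{\chi(n)}z),\quad n\in\Z^k.$$
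It is a closed manifold, with metric $|dt|^2+\sum e^{2\chi_i(t)}dz_i^2$ and volume $dt\,dz$. The formula $\rho_a(t,z)=(t+a,z)$ defines a volume preserving Anosov action of $\R^k$ on $Y$.

Let $f$ be a hyperbolic automorphism of $X=\T^m$ and let $\tau\colon X\to\R^k$ be smooth. We study the skew product
\begin{equation}\label{F}
F(x,y)=\big(fx,\rho_{\tau(x)}y\big).
\end{equation}
Write $S_n\tau=\sum_{i=0}^{n-1}\tau\circ f^i$, and let $\Rot(\tau)\subset\R^k$ be the set of integrals of $\tau$ against $f$-invariant probability measures. Let $\nu<1$ be the larger of the spectral radii of $f|E^s$ and $f^{-1}|E^u$, and put $\kappa=\max_{i,x}e^{|\chi_i(\tau(x))|}$.

\begin{theorem}\label{thmK}
Suppose that $\kappa^{13}\nu<1$ and that $0$ is an interior point of $\Rot(\tau)$. Then every $C^2$ diffeomorphism sufficiently $C^1$ close to $F$ is partially hyperbolic, center bunched and essentially accessible. In particular, $F$ is stably Kolmogorov.
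\end{theorem}

An ergodic system of positive entropy is \emph{loosely Bernoulli} exactly when one of its first return maps is Bernoulli \cite{Fel76,ORW82}.

\begin{theorem}\label{thmB}
Suppose that $\int\tau\,d\vol=0$ and that $\tau$ is not a coboundary. Then no first return map of $F$ to a set of positive volume is Bernoulli.
\end{theorem}

\begin{example}\label{ex}
Take $k=2$, the field $\mathbb Q(\cos\frac{2\pi}7)$, and
$$f=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \tau(x_1,x_2)=c\,(\cos2\pi x_1,\sin2\pi x_1),$$
with $c>0$ small. Then $\kappa^{13}\nu<1$ and $\tau$ has mean zero. By orthogonality of characters, $S_n\tau/\sqrt n$ has covariance matrix $\frac{c^2}2I$, so $\tau$ is not a coboundary. This matrix is the Hessian at $s=0$ of the pressure of $\langle s,\tau\rangle$ \cite{PP90}. The gradient of the pressure takes values in $\Rot(\tau)$ and vanishes at $s=0$. Hence $0$ is an interior point of $\Rot(\tau)$.
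\end{example}

Both theorems apply to this example.

\begin{corollary}\label{main}
There is a real-analytic volume preserving diffeomorphism of a closed seven-dimensional manifold that is stably Kolmogorov and is not loosely Bernoulli. In particular, it is not Bernoulli.
\end{corollary}

Rudolph's example, which has a geodesic flow in the fiber, cannot serve the same purpose.

\begin{proposition}\label{rank1}
Let $\varphi_s$ be a smooth volume preserving Anosov flow on a closed connected manifold, and let $\tau\colon X\to\R$ be smooth with mean zero. Then the map $(x,y)\mapsto(fx,\varphi_{\tau(x)}y)$ is a $C^\infty$ limit of volume preserving diffeomorphisms that are not ergodic.
\end{proposition}

\begin{remark}
The map $F$ is not accessible, since its strong foliations are tangent to the sets $X\times(\rho\text{-orbit})$. Corollary \ref{main} therefore does not answer the question in \cite{DKRH24} of whether accessibility implies the Bernoulli property. It shows that stable essential accessibility does not.
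\end{remark}

\begin{remark}
The proof of Theorem \ref{thmK} separates perturbations that preserve the accessibility foliation from those that destroy it, as F.~Rodriguez Hertz did for toral automorphisms \cite{RH05}. His argument uses a two-dimensional center. In place of it we prove Proposition \ref{section}, a local statement on orbits of groups of $C^1$ diffeomorphisms. It is in the spirit of Yamabe's theorem \cite{Yam50} and of the expectation that accessibility classes are manifolds \cite{Wil13,RHV20}.

The proof of Theorem \ref{thmB} follows the multiscale scheme of \cite{Kal82,Rud88}, with exponential mixing in the fiber used as in \cite{DDKN22}. The theorem of \cite{DDKN22} covers neither our fiber nor first return maps, so we give a full proof.
\end{remark}

\subsection{Structure of the paper}

Section \ref{s2} lists the results that we quote. In \S\ref{s3} we describe the foliations and holonomies of a perturbation of $F$. Theorem \ref{thmK} is proved in \S\ref{s4}, Theorem \ref{thmB} in \S\ref{s5}, and Proposition \ref{rank1} in \S\ref{s6}.

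\section{Preliminaries}\label{s2}

We use the standard theory of a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ \cite{HPS77,PSW97}. For a $C^2$ diffeomorphism, the three bundles are H\"older and the strong foliations $W^s,W^u$ are absolutely continuous. The ball of radius $R$ about $y$ in its strong leaf is denoted by $W^s_R(y)$ or $W^u_R(y)$.

Suppose that $E^s$ is contracted in forward time, and $E^u$ in backward time, by a factor at most $\nu$. If the center rates lie in $[\kappa^{-1},\kappa]$ and $\kappa^2\nu<1$, then the map is \emph{center bunched}. It is \emph{essentially accessible} if every measurable set that is a union of $W^s$-leaves and also a union of $W^u$-leaves is null or conull.

\begin{theorem}[\cite{BW10}]\label{BW}
A volume preserving, partially hyperbolic, center bunched and essentially accessible $C^2$ diffeomorphism has the $K$-property.
\end{theorem}

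Since $k\ge2$, no two of the $\chi_i$ are negatively proportional. This gives the following cocycle rigidity, which is our only use of higher rank.

\begin{theorem}[\cite{KS94,KNT00}]\label{KS}
Let $c$ be a real H\"older cocycle over the action $n\mapsto e^{\chi(n)}$ on $\R^{k+1}/\Gamma$. Then $c(n,z)=\omega(n)+u(e^{\chi(n)}z)-u(z)$, with $\omega$ a homomorphism and $u$ continuous.
\end{theorem}

We need the parametric Poincar\'e--Miranda theorem.

\begin{lemma}[\cite{Bro60}]\label{PM}
Let $\Theta\colon[-1,1]^d\times[0,1]\to\R^d$ be continuous, with $\pm\Theta_j(q,s)\ge0$ whenever $q_j=\pm1$. Then the zero set of $\Theta$ contains a continuum that meets both $\{s=0\}$ and $\{s=1\}$.
\end{lemma}

In particular each $\Theta(\cdot,s)$ has a zero. Any two points of the continuum are joined by paths along which $\Theta$ is arbitrarily small.

Under the hypotheses of Theorem \ref{thmB}, the standard moment bounds and the Berry--Esseen theorem for Anosov maps (see \cite{GH88}) give
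\begin{equation}\label{BE}
\|S_n\tau\|_{L^q}\le C_q\sqrt n\quad(q<\infty),\qquad \vol\{|S_n\tau|\le r\}\le Cr/\sqrt n\quad(r\ge1).
\end{equation}

Finally, let $H$ be a subgroup of $\Diff^1(Y)$, with the $C^1$ topology. An \textbf{$H$-path} is a path $s\mapsto g_sy$, where $s\mapsto g_s\in H$ is continuous. Lifts of such paths to $\tY$ are also called $H$-paths. A diffeomorphism that normalizes $H$ maps $H$-paths to $H$-paths. We call $H$ \textbf{ergodic} if every measurable $H$-invariant subset of $Y$ is null or conull. The group $H$ need not preserve volume.

\section{Invariant foliations and holonomies}\label{s3}

Throughout \S\ref{s3} and \S\ref{s4} we assume the hypotheses of Theorem \ref{thmK}. The map $F$ is partially hyperbolic, with center leaves $\{x\}\times Y$. Let $G$ be a $C^2$ diffeomorphism that is $C^1$ close to $F$. We enlarge $\kappa$ and $\nu$ slightly, keeping $\kappa^{13}\nu<1$, so that they bound the rates of $G$. Then $G$ is center bunched and $2$-normally hyperbolic.

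By \cite{HPS77}, $G$ has a center foliation $\{L_x\}_{x\in X}$ with $G(L_x)=L_{fx}$. The leaves are uniformly $C^2$ graphs over $Y$, and $L_x$ is $C^1$ close to $\{x\}\times Y$. We identify each leaf with $Y$ by projection. Then $G\colon L_x\to L_{fx}$ becomes a diffeomorphism $G_x$ of $Y$ that is $C^1$ close to $\rho_{\tau(x)}$. The maps $G_x^{\pm1}$ are $\kappa$-Lipschitz and uniformly bounded in $C^2$. Put $G^n_x=G_{f^{n-1}x}\circ\dots\circ G_x$.

If $x'$ lies on the stable or unstable leaf of $x$, sliding along the corresponding strong leaves of $G$ defines a holonomy $h_{x,x'}\colon L_x\to L_{x'}$. For $G=F$ it equals $\rho_{\beta(x,x')}$, where $\beta(x,x')$ is respectively
$$\sum_{n\ge0}\big(\tau(f^nx)-\tau(f^nx')\big)\qquad\text{or}\qquad-\sum_{n\ge1}\big(\tau(f^{-n}x)-\tau(f^{-n}x')\big).$$

\begin{lemma}\label{hol}
For $x,x'$ at bounded distance along a leaf, the maps $h_{x,x'}$ are uniformly bounded in $C^{3/2}$ and depend continuously on $(x,x')$ in $C^1$. As $G\to F$ in $C^1$, they converge to $\rho_{\beta(x,x')}$ in $C^0$, uniformly in $(x,x')$.
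\end{lemma}

\begin{proof}
We treat the stable case. Put $h_n=(G^n_{x'})^{-1}\circ G^n_x$. The points $G^n_{x'}h_{x,x'}y$ and $G^n_xy$ are $C\nu^n$-close, so $d_{C^0}(h_n,h_{x,x'})\le C(\kappa\nu)^n$, uniformly in $G$. This gives the last assertion, and continuity in $C^0$.

Embed $Y$ in a Euclidean space. The chain rule gives $\|h_n\|_{C^2}\le C_Gn\kappa^{4n}$. By interpolation,
$$\|h_{n+1}-h_n\|_{C^{3/2}}\le C_G\,n\,(\kappa^{13}\nu)^{n/4},$$
which is summable. Continuity in $C^0$ and a uniform $C^{3/2}$ bound imply continuity in $C^1$.
\end{proof}

The constant $C_G$ is not uniform in $G$. We will therefore never assume that $h_{x,x'}$ is $C^1$ close to $\rho_{\beta(x,x')}$.

An \emph{$su$-path} is a polygonal path in $\R^m$ each of whose legs is parallel to the stable or the unstable space of $f$. Composing along the legs of such a path $\gamma$ defines a holonomy $h_\gamma$, and summing along them defines $\beta(\gamma)\in\R^k$. If $\gamma$ goes from $x$ to $x'$, then
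\begin{equation}\label{equiv}
h_{f\gamma}\circ G_x=G_{x'}\circ h_\gamma,\qquad \beta(f\gamma)-\beta(\gamma)=\tau(x')-\tau(x).
\end{equation}
The holonomies of the closed $su$-paths based at a lift of $x$ form a group. Let $H_x$ be its path component of the identity in $\Diff^1(Y)$. If $\gamma$ goes from $x$ to $x'$, then $h_\gamma$ conjugates $H_x$ to $H_{x'}$. If $f^px=x$, then $G^p_x$ normalizes $H_x$.

The next lemma adapts an argument that is standard for compact group extensions \cite{BW99}.

\begin{lemma}\label{family}
Fix $x\in X$ and $R,\eps>0$. If $G$ is close enough to $F$, then $H_x$ contains a continuous, $C^{3/2}$ bounded family $h_b$, $b\in[-R,R]^k$, such that $h_0=\id$ and $d_{C^0}(h_b,\rho_b)<\eps$.
\end{lemma}

\begin{proof}
Consider continuous families $\gamma_s$, $s\in[0,1]$, of closed $su$-paths at $x$, with a fixed number of legs and with $\gamma_0$ constant. Let $\mathcal B$ be the uniform closure of the set of paths $s\mapsto\beta(\gamma_s)$. It is closed under sums, negatives, and precomposition with continuous self-maps of $[0,1]$ that fix $0$. Hence $V=\{v:(s\mapsto sv)\in\mathcal B\}$ is a linear subspace, and $\mathcal B$ contains every path in $V$ that starts at $0$.

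Every path in $\mathcal B$ lies in $V$. Otherwise $\mathcal B$ contains a nonconstant path in $V^\perp$. Stop it when its norm first reaches $1/N$, and concatenate $N$ copies. A subsequence of the resulting paths converges to $s\mapsto sv$, with $v$ a unit vector in $V\cap V^\perp$. This is absurd.

Suppose that a linear form $\ell\ne0$ vanishes on $V$. Every closed $su$-path at $x$ can be shrunk by homotheties, so $\ell\beta$ vanishes on it. We may therefore define a continuous function on $\R^m$ by $u(x')=\ell\beta(\gamma)$, where $\gamma$ goes from $x$ to $x'$. For $n\in\Z^m$, the function $u(\cdot+n)-u$ is a constant $c(n)$, and $c$ is additive. By \eqref{equiv}, $\ell\tau-(u\circ f-u)$ is constant. Since $\tau$ is periodic, $c\circ f=c$, and so $c=0$. Thus $\ell\tau$ is cohomologous to a constant, which is impossible because $\Rot(\tau)$ has interior.

So $V=\R^k$. Concatenating one family for each coordinate axis, we obtain a continuous family $\gamma_b$ with $\gamma_0$ constant and $|\beta(\gamma_b)-b|<\eps/2$. Put $h_b=h_{\gamma_b}$ and apply Lemma \ref{hol}.
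\end{proof}

We now turn to periodic fibers. The cones
$$\mathcal C_j=\{a\in\R^k:\chi_j(a)>0,\ \chi_i(a)<0\text{ for all }i\ne j\},\qquad 1\le j\le k+1,$$
are open and nonempty. Fix $a\in\mathcal C_1$, and let $P$ be a $C^2$ diffeomorphism of $Y$ that is $\eps$-close to $\rho_a$ in $C^1$. For small $\eps$ it is partially hyperbolic, with $\dim E^u=1$ and $\dim E^c=\dim E^s=k$. We lift it to the map of $\tY$ that is close to $\rho_a$.

\begin{lemma}\label{coord}
If $\eps$ is small, there is a continuous map $Z=(Z_1,Z')\colon\tY\to\R\times\R^k$ with the following properties.
\begin{enumerate}[(a)]
\item $Z\circ P=Z$ and $|Z_i-z_i|\le\eps'e^{-\chi_i(t)}$, where $\eps'\to0$ as $\eps\to0$.
\item The level sets of $Z$ are the center leaves of $P$. They are $C^1$ graphs over $t$, and $(t,Z)$ is a homeomorphism of $\tY$ that commutes with the deck maps.
\item $Z_1$ is constant on strong stable leaves, and $Z'$ on strong unstable leaves.
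\item The homeomorphism $Z(0,\cdot)$ of $\R^{k+1}/\Gamma$ and its inverse are H\"older.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit foliation of $\rho$ is smooth. By \cite{HPS77}, there is a homeomorphism $\mathfrak h$ near the identity that maps center leaves of $P$ to orbits, such that $\mathfrak hPy$ and $\rho_a\mathfrak hy$ lie on a common local orbit. Lift $\mathfrak h$ and put $Z=z\circ\mathfrak h$. This gives (a). It also gives (b), because $E^c$ is uniformly close to the $t$-direction.

Along forward orbits $\chi_1(t)$ tends to $+\infty$ at a linear rate. Along backward orbits, so does $\chi_i(t)$ for each $i>1$. Hence (a) implies (c).

For (d), let $y,y'$ be points of $\{t=0\}$ at a small distance $\delta$. Write $P^ny=(t_n,z_n)$ and $P^ny'=(t'_n,z'_n)$, and put $v_n=\big(t_n'-t_n,\,e^{\chi(t_n)}(z'_n-z_n)\big)$. As long as $|v_n|\le1$,
$$v_{n\pm1}=\operatorname{diag}(I,e^{\pm\chi(a)})\,v_n+O(\eps|v_n|).$$
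Thus $|v_n|\le1$ for $|n|\le c\log(1/\delta)$. Applying (a) at the two extreme times gives $|Z(y)-Z(y')|\le C\delta^{c'}$.

Conversely, $v_0$ has no $t$-component, so its largest coordinate is an unstable or a stable one. The corresponding cone is invariant and expanded in forward or backward time, respectively. Within $C\log(1/\delta)$ steps, some $z$-coordinate of $v_n$ therefore reaches a size bounded below independently of $\eps$. By (a), $|Z(y)-Z(y')|\ge\delta^{C'}$.
\end{proof}

\section{Stable Kolmogorov property}\label{s4}

\subsection{Local sections for groups of diffeomorphisms}

\begin{proposition}\label{section}
Let $H$ be any subgroup of $\Diff^1(Y)$. There are a nonempty open set $B\subset Y$, an integer $e\ge0$, a Lipschitz map $\Lambda\colon B\to\R^e$ and a compact set $\mathcal K\subset H$ such that:
\begin{enumerate}[(a)]
\item if $\Lambda(y)=\Lambda(y')$, then $y'\in\mathcal Ky$;
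\item $\Lambda$ is constant on every $H$-path contained in $B$;
\item $D\Lambda$ is surjective wherever it exists.
\end{enumerate}
\end{proposition}

\begin{proof}
We work near the origin of a chart, and in this proof $z$ denotes a point of the chart. As $g\to\id$ in $C^1$,
\begin{equation}\label{transl}
gz'-gz=z'-z+o(|z'-z|),
\end{equation}
uniformly in $z,z'$. An \emph{isotopy} is a continuous path $(g_s)_{s\in[0,1]}$ in $H$ with $g_0=\id$. Its \emph{size} at $z$ is $\max_s|g_sz-z|$, and its \emph{displacement} is $g_1z-z$. We extend it to all real times by $g_{i+s}=g_sg_1^i$, $i\in\Z$.

\medskip\noindent\emph{Step 1: a maximal space of directions.}
Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$ and the words ``large $n$'' refer to it. Given $z_n\to0$ and $r_n\to0$, consider sequences of isotopies that tend uniformly to $\id$ in $C^1$ and have size $O(r_n)$ at $z_n$. Let $V(z_n,r_n)$ be the span of the limits of their displacements divided by $r_n$. By \eqref{transl}, this space is unchanged if $z_n$ is moved by $O(r_n)$. It is also unchanged if $r_n$ is replaced by a comparable sequence.

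Choose $z_n,r_n$ so that $V=V(z_n,r_n)$ has maximal dimension $d$. After a linear change of chart, $V=\R^d\times\{0\}$ and each basis vector $e_j$, $j\le d$, is such a limit, for isotopies $g^{n,j}$. Let $\pi$ and $\pi^\perp$ be the projections to $V$ and $V^\perp$. Put $B_n=B(z_n,r_n)$, $Q=[-1,1]^d$ and
$$\Phi_n(q)=g^{n,1}_{L_0q_1}\cdots g^{n,d}_{L_0q_d},\qquad q\in Q.$$
By \eqref{transl}, for $z\in B_n$ and large $n$, the vector $(\Phi_n(q)z-z)/r_n-L_0q$ is bounded independently of $L_0$. Fixing $L_0$ large, we obtain, uniformly in $z\in B_n$ and $q\in Q$,
\begin{equation}\label{ess}
\pm(\Phi_n(q)z-z)_j\ge2r_n\ \text{ if }q_j=\pm1,\qquad \pi^\perp(\Phi_n(q)z-z)=o(r_n).
\end{equation}
The second estimate holds by the definition of $V$.

Let $\mathcal T_n$ consist of $\Phi_n(Q)$, the elements of $H$ within $1/n$ of $\id$, and all their inverses. Let $M$ be a large multiple of $4$, depending only on $d$, to be fixed in Step 4. The set $\mathcal T_n^M$ of products of $M$ elements of $\mathcal T_n$ shrinks to $\id$. A \emph{steep step of length $\sigma>0$} at $z$ is an isotopy in $\mathcal T_n^M$, of size $\sigma$ at $z$, whose displacement $v$ satisfies $|v|=\sigma$ and $|\pi v|\le\sigma/2$.

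\medskip\noindent\emph{Step 2: subdivision.}
Let $z\in B_n$ and $0<\sigma\le r_n/10$, and suppose that there is no steep step of length $10\sigma$ at $z$. Put $I=\lfloor r_n/\sigma\rfloor$ and fix $j\le d$. We claim that there are $2I$ isotopies in $\mathcal T_n^2$, of size at most $10\sigma$ at $z$, whose displacements satisfy
\begin{equation}\label{chords}
\pi v_i=\sigma e_j+o(\sigma),\qquad \sum_i v_i=2I\sigma e_j+o(r_n).
\end{equation}
The errors are uniform in $z,\sigma,i$.

By \eqref{ess} and Lemma \ref{PM}, there is a path $q(s)$ in $Q$ such that $y(s)=\Phi_n(q(s))z$ has the following properties. The $j$th coordinate $\xi(s)$ of $y(s)-z$ runs from below $-r_n$ to above $r_n$, and the other coordinates of $\pi(y(s)-z)$ are at most $\sigma/n$ in absolute value. For $|i|\le I$, let $s_i$ be the first time at which $\xi=i\sigma$.

Let $u$ be a minimum point of $\xi$ on $[s_i,s_{i+1}]$, and put $\bar\xi=\min(\xi,i\sigma)$. Consider the function $\bar\xi(s)-\bar\xi(s')$ on the rectangle $[s_i,u]\times[u,s_{i+1}]$. It is nonnegative on the sides $s=s_i$ and $s'=u$, and nonpositive on the other two. Parametrize the rectangle by a square, two opposite sides of which collapse to the corners $(u,u)$ and $(s_i,s_{i+1})$. Lemma \ref{PM} gives a path between these corners along which the function is as small as we like. Since $\xi\le(i+1)\sigma$ on $[s_i,s_{i+1}]$, we have $|\pi(y(s')-y(s))|\le2\sigma$ along this path.

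Along the same path, $\Phi_n(q(s))^{-1}\Phi_n(q(s'))$ is an isotopy. By \eqref{transl}, it moves $z$ by $y(s')-y(s)$, up to a relative error $o(1)$. If it ever moved $z$ by $10\sigma$, stopping it at the first such time would give a steep step. So its size is at most $10\sigma$, and its displacement is $v_i=y(s_{i+1})-y(s_i)+o(\sigma)$. Summing over $i$ and using \eqref{ess} gives \eqref{chords}.

\medskip\noindent\emph{Step 3: for large $n$, there is no steep step of length at most $r_n$ at any point of $B_n$.}
Suppose that there is one at $z'_n\in B_n$, and let $\sigma_n$ be the supremum of the lengths at most $r_n$ of steep steps at $z'_n$. Steep steps of length between $\sigma_n/2$ and $\sigma_n$ show that $V'=V(z_n',\sigma_n)$ is not contained in $V$. In particular $\sigma_n=o(r_n)$, so Step 2 applies with $\sigma=\sigma_n$.

By the definition of $V'$, the vectors $v_i$ are within $o(\sigma_n)$ of $V'$. This is uniform in $i$, as one sees by choosing the worst $i$ for each $n$. Their sum is therefore within $o(r_n)$ of $V'$, and \eqref{chords} gives $e_j\in V'$. This holds for every $j$, so $V\subsetneq V'$. This contradicts the maximality of $d$.

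\medskip\noindent\emph{Step 4: closing loops.}
Step 2 now applies for all $z\in B_n$ and $\sigma\le r_n/10$. For each $j$, choose one of the isotopies that it provides, call it $\psi^j$, and put
$$\Phi_{z,\sigma}(q)=\psi^1_{Lq_1}\cdots\psi^d_{Lq_d}\in\mathcal T_n^{2d(L+1)},\qquad q\in Q.$$
By \eqref{transl}, there is $C_1=C_1(d)\ge1$ such that, for any fixed integer $L$, large $n$ and $|z'-z|\le L\sigma$,
\begin{equation}\label{fam}
|\pi(\Phi_{z,\sigma}(q)z'-z')-L\sigma q|\le C_1\sigma,\qquad|\Phi_{z,\sigma}(q)z'-z'|\le C_1(L|q|+1)\sigma.
\end{equation}
Fix $L\ge8C_1(C_1+1)$, then $M\ge24d(L+1)+4$, and then a large $n$.

Call an isotopy $g$ \emph{admissible} at $z$ with bound $r$ if it lies in $\mathcal T_n^{M/4}$, has size at most $r$ at $z$, and $B(z,2r)\subset B_n$. We claim that for such an isotopy
\begin{equation}\label{close}
\pi(g_1z-z)=0\quad\Longrightarrow\quad g_1z=z.
\end{equation}
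Let $\theta\le1$ be the supremum of $|g_1z-z|/r$ over all admissible $(g,z,r)$ with $\pi(g_1z-z)=0$. Given such a triple, put $\sigma=2r/L$ and $\Phi=\Phi_{z,\sigma}$. By \eqref{fam} and Lemma \ref{PM}, the function $\pi(\Phi(q)g_sz-z)$ vanishes on a continuum that joins two points $(q^0,0)$ and $(q^1,1)$.

We have $\Phi(q^0)z=\Phi(q^1)g_1z$. Indeed, otherwise follow $\Phi(q)g_s\Phi(q^0)^{-1}$ along a path close to the continuum. Stopping at the first exit from a small ball gives a steep step at $\Phi(q^0)z$, against Step 3. Consequently
$$g_1z-z=\big(\Phi(q^0)z-z\big)-\big(\Phi(q^1)g_1z-g_1z\big).$$
Both terms on the right lie in $V^\perp$, so \eqref{fam} gives $L|q^i|\le C_1$. Hence the isotopies $u\mapsto\Phi(uq^i)$ are admissible with bound $r/4$, at $z$ and $g_1z$ respectively. Each term is thus at most $\theta r/4$ in norm. So $\theta\le\theta/2$, which proves \eqref{close}.

\medskip\noindent\emph{Step 5: the section.}
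Take $\sigma_0$ much smaller than $r_n$, and put $B=B(z_n,\sigma_0)$, $\Phi=\Phi_{z_n,\sigma_0}$ and $\Sigma=z_n+V^\perp$. For $z\in B$, by \eqref{fam} and Lemma \ref{PM}, there is $q$ with $\Phi(q)z\in\Sigma$. Define $\Lambda(z)=\pi^\perp\Phi(q)z$.

Suppose that an isotopy in $\mathcal T_n$ carries $z$ to $z'$ within $B$, and that $\Phi(q)z$ and $\Phi(q')z'$ lie in $\Sigma$. These two points are joined, through $z$ and $z'$, by an admissible isotopy of size $O(\sigma_0)$. By \eqref{close} they coincide. So $\Lambda$ is well defined and is locally constant along $H$-paths in $B$, which is (b). Part (a) holds with $\mathcal K=\Phi(Q)^{-1}\Phi(Q)$.

Finally, let $z,z'\in B$, $w=\Phi(q)z\in\Sigma$ and $w'=\Phi(q)z'$. By \eqref{transl}, $w'-w$ differs from $z'-z$ by at most $\delta|z'-z|$, where $\delta$ is as small as we like if $n$ was taken large. If $\sigma=|\pi(w'-w)|>0$, some $\Phi_{w',\sigma}(q')$ moves $w'$ into $\Sigma$ by a distance at most $C(d)\sigma$. By \eqref{close}, the point reached is the one that defines $\Lambda(z')$. Thus
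$$|\Lambda(z')-\Lambda(z)-\pi^\perp(z'-z)|\le C(d)\big(|\pi(z'-z)|+\delta|z'-z|\big).$$
So $\Lambda$ is Lipschitz, and $D\Lambda$ is invertible on $V^\perp$ wherever it exists.
\end{proof}

\subsection{Ergodicity of the holonomy group}\label{s42}

In this subsection $a$, $P$ and $Z$ are as in Lemma \ref{coord}, and all invariant foliations are those of $P$. We assume that $H\subset\Diff^1(Y)$ is a group normalized by $P$, and that it contains a family $h_b$, $b\in[-R,R]^k$, as in Lemma \ref{family}. We lift $h_b$ to the map of $\tY$ that is close to $\rho_b$.

We take $R\ge1$ large, depending only on $Y$, and then $\eps$ small, depending on $R$ and $a$, so that
\begin{equation}\label{cross}
\text{for all }y,y'\in Y\text{ there is }b\text{ with }h_b(W^s_R(y))\cap W^u_R(y')\ne\varnothing.
\end{equation}
To see that this is possible, choose lifts of $y,y'$ at distance at most $\diam Y$. For $P=\rho_a$ and $h_b=\rho_b$, the parameter $b$, the stable leaf and the unstable leaf move the coordinates $t$, $(z_2,\dots,z_{k+1})$ and $z_1$ independently. For large $R$, the sign conditions of Lemma \ref{PM} hold with a uniform margin. They persist for small $\eps$, because strong leaves of bounded radius depend continuously on $P$.

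\begin{lemma}\label{flat}
Suppose that $Z_1$ is not constant along some $H$-path. Let $\Lambda$ be a continuous map on an open set $B\subset\tY$ that is constant on every $H$-path in $B$. Then $\Lambda$ is locally constant on each level set of $Z'$.
\end{lemma}

\begin{proof}
Fix $y\in B$. By Lemma \ref{coord}(b), $(t,Z_1)$ are coordinates on the level set of $Z'$ through $y$. It suffices to approximate each short coordinate segment that starts at $y$ by $H$-paths.

Choose an $H$-path $\gamma$ and a point $w$ on it with $Z_1(\gamma(0))<Z_1(w)<Z_1(\gamma(1))$. For large $n$, put $y_n=P^{-n}y$, and choose a deck map $D$ such that $DP^nw$ is within $\diam Y$ of $y_n$. Put $\gamma_n=DP^n\gamma$, $l=\lceil10\eps n\rceil$ and
$$\Theta(b,s)=P^nh_b^l\gamma_n(s),\qquad b\in[-1,1]^k,\quad s\in[0,1].$$
The image under $\Theta$ of any path is an $H$-path.

Each application of $P$ adds $a$ to $t$, and each application of $h_b$ adds $b$, up to an error at most $\eps$. Hence $|t(\gamma_n(s))-t(y_n)|\le2\eps n+O(1)$, and
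\begin{equation}\label{tcoord}
|t(\Theta(b,s))-t(y)-lb|\le4\eps n+\eps l+O(1)\le\tfrac35l.
\end{equation}

Put $\lambda=\frac12\min_i|\chi_i(a)|$ and $\zeta_i=e^{\chi_i(t(y_n))}(Z_i-Z_i(y))$. Recall that $P$ preserves $Z$, so that $Z(y_n)=Z(y)$, and that the deck maps commute with $(t,Z)$. Since $t(P^nw)=na+O(\eps n)$, for large $n$ we obtain
$$\zeta_1(\gamma_n(0))\le-e^{\lambda n},\qquad\zeta_1(\gamma_n(1))\ge e^{\lambda n},\qquad\zeta_i(\gamma_n(s))=O(1)\quad(i>1).$$
During the $l$ applications of $h_b$, the coordinate $t$ stays within $O(\eps n)$ of $t(y_n)$. By Lemma \ref{coord}(a), each application changes $Z_i$ by $O(e^{-\chi_i(t)})$. Altogether $\zeta_i$ changes by at most $e^{C\eps n}$, where $C$ depends only on $Y$. We may assume that $C\eps<\lambda$. The final $P^n$ does not change $\zeta_i$.

We have $\chi_1(t(y_n))\le0$, and $\chi_i(t(y_n))\ge\lambda n$ for $i>1$. Hence, uniformly as $n\to\infty$,
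$$Z'(\Theta(b,s))\to Z'(y),\qquad Z_1(\Theta(b,0))\to-\infty,\qquad Z_1(\Theta(b,1))\to+\infty.$$
Together with \eqref{tcoord}, this shows that each coordinate of $(t,Z_1)\circ\Theta-(t,Z_1)(y)$ is large, with opposite signs, on the corresponding pair of faces. Apply Lemma \ref{PM} to all of these coordinates but one, and pass to a subpath. This gives $H$-paths that converge to any prescribed coordinate segment starting at $y$.
\end{proof}

\begin{proposition}\label{nonrigid}
If $Z_1$ is not constant along some $H$-path, then $H$ is ergodic.
\end{proposition}

\begin{proof}
Take $B,\Lambda,\mathcal K$ from Proposition \ref{section}. By Rademacher's theorem, $\Lambda$ is differentiable at some point $w$, and we may assume that $\Lambda(w)=0$. By Lemmas \ref{flat} and \ref{coord}(c), $\Lambda$ is constant on a short unstable segment $J$ centered at $w$. Choose $N$ with $P^NJ\supset W^u_R(P^Nw)$, and consider the compact family
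$$\mathcal F=\{g\circ P^{-N}\circ h_b:\ g\in\mathcal K,\ b\in[-R,R]^k\}.$$
Each $\phi\in\mathcal F$ normalizes $H$, and $\phi(E)=P^{-N}E$ for every $H$-invariant set $E$.

Let $y\in Y$. By \eqref{cross} and Proposition \ref{section}(a), there are $y'\in W^s_R(y)$ and $\phi\in\mathcal F$ with $\phi(y')=w$. Lemma \ref{flat} applies to $\Lambda\circ\phi$, so the derivative of $\Lambda\circ\phi$ at $y'$ vanishes on $E^c\oplus E^u$. Its restriction to $E^s$ is therefore surjective, with a right inverse that is bounded independently of $y$.

Adjoin to $\Lambda\circ\phi$ suitable $k-e$ coordinate functions on the stable leaf. We obtain a uniformly Lipschitz map from a neighborhood of $y'$ in $W^s_1(y')$, of uniform size, to $\R^e\times\R^{k-e}$. It sends $y'$ to $0$, and its derivative there is uniformly invertible. The error term in its first order expansion is also uniform, because $\mathcal F$ is compact. By Lemma \ref{PM}, its image contains a cube $\mathcal Q=(-r,r)^k$, with $r$ independent of $y$.

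Let $E$ be measurable and $H$-invariant. By Proposition \ref{section}(a), $B\cap P^{-N}E=\Lambda^{-1}(\widehat E)$ for some $\widehat E\subset\R^e$. The part of $\mathcal Q$ outside $\widehat E\times\R^{k-e}$ is covered by the image of $W^s_{R+1}(y)\setminus E$, so its outer measure is at most $C\vol^s(W^s_{R+1}(y)\setminus E)$. The same argument applies to $E^c$ and the rest of $\mathcal Q$. Hence there is $c>0$, independent of $E$, such that
\begin{equation}\label{lower}
\vol^s\big(W^s_{R+1}(y_1)\setminus E\big)+\vol^s\big(W^s_{R+1}(y_2)\cap E\big)\ge c\qquad\text{for all }y_1,y_2\in Y.
\end{equation}

On the other hand, let $A$ have positive volume and let $\eta>0$. By absolute continuity, $A$ has density at least $1-\eta$ in some stable ball $W$. For large $n$, cover the $P^{-n}$-image of the concentric ball of half the radius by stable balls of radius $R+1$, with bounded overlap and contained in $P^{-n}W$. By bounded distortion along stable leaves, $P^{-n}A$ has density at least $1-C\eta$ in one of these balls.

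If $A$ is $H$-invariant and neither null nor conull, apply this to $A$ and $A^c$ with the same $n$. For small $\eta$, the $H$-invariant set $E=P^{-n}A$ violates \eqref{lower}.
\end{proof}

\begin{proposition}\label{rigid}
If $Z$ is constant along every $H$-path, then $H$ is ergodic.
\end{proposition}

\begin{proof}
Each $h_b$ preserves each center leaf in $\tY$. By Lemma \ref{PM}, if $y,y'$ lie on one leaf and $|t(y)-t(y')|\le\frac12$, then $y'=h_by$ for some $b$. So $H$-invariant sets are unions of center leaves.

Let $\eta_{t,t'}$ be the holonomy along center leaves between the slices at $t$ and $t'$, where $|t-t'|\le\frac12$. Given $z$, choose $b$ with $h_b(t,z)=(t',\eta_{t,t'}z)$. For $z'$ near $z$, the point $\eta_{t,t'}z'$ is obtained by sliding $h_b(t,z')$ a distance $O(|z'-z|)$ along its center leaf. The family $h_b$ is $C^{3/2}$ bounded and $E^c$ is H\"older. So there are $\theta>0$ and linear maps $\mathcal L_z$ such that
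$$\eta_{t,t'}z'=\eta_{t,t'}z+\mathcal L_z(z'-z)+O(|z'-z|^{1+\theta}),$$
uniformly in $z$ and locally uniformly in $t$. Hence the maps $\eta_{t,t'}$ are locally uniformly $C^{1+\theta}$, and $(t,z)\mapsto(t,\eta_{0,t}z)$ is a $C^1$ diffeomorphism. In particular the center foliation is $C^1$.

The maps $\alpha(n)=D_n\circ\eta_{0,n}$ form a $C^{1+\theta}$ action of $\Z^k$ on the torus $\{0\}\times\R^{k+1}/\Gamma$. By Lemma \ref{coord}(b) and (d), $Z(0,\cdot)$ is a bi-H\"older conjugacy from $\alpha$ to the linear action. By Theorem \ref{KS},
$$\log|\det D\alpha(n)|=\omega(n)+u\circ\alpha(n)-u$$
with $u$ continuous. So $\alpha(n)$ has constant Jacobian $e^{\omega(n)}$ with respect to the finite measure $e^{-u}dz$. It follows that this measure is $\alpha$-invariant.

We finish with the Hopf argument. Let $A$ be measurable and $H$-invariant. Its trace on the torus is measurable and $\alpha$-invariant. Apply Birkhoff's theorem to $\alpha(n)^{\pm1}$, for some $n\in\mathcal C_1\cap\Z^k$. It shows that $A$ agrees up to null sets with a set $A^s$ whose lift is a union of level sets of $Z_1$. Likewise $A$ agrees with a set $A^u$ whose lift is a union of level sets of $Z'$.

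By Lemma \ref{coord}(c) and the absolute continuity of $W^s$, for almost every $y\in A$, almost all of $W^s_1(y)$ lies in $A^u$. Saturate a small piece of this ball by local center leaves. We obtain a $C^1$ disc of uniform size, transverse to $W^u$, almost all of which lies in $A^u$. By the absolute continuity of $W^u$, almost all of a ball of uniform radius about $y$ lies in $A$. Since $Y$ is connected, $A$ is null or conull.
\end{proof}

\subsection{Proof of Theorem \ref{thmK}}

\begin{proof}[Proof of Theorem \ref{thmK}]
The set $\Rot(\tau)$ meets every cone $\mathcal C_j$, and periodic measures are dense among the $f$-invariant ones. So for each $j$ there is a point $x_j$, of some period $p_j$, with $a_j=S_{p_j}\tau(x_j)\in\mathcal C_j$. Choose $R$ and $\eps$ so that \S\ref{s42} applies to every $a_j$, with the index $j$ in the role of $1$. Take $G$ so close to $F$ that $P_j=G^{p_j}_{x_j}$ is $\eps$-close to $\rho_{a_j}$ in $C^1$, and that Lemma \ref{family} holds at every $x_j$. Let $Z^{(j)}$ be the map that Lemma \ref{coord} associates with $P_j$.

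We claim that one of the groups $H_{x_j}$ is ergodic. If some $Z^{(j)}_j$ is not constant along an $H_{x_j}$-path, this is Proposition \ref{nonrigid}.

Otherwise, let $g_j$ be the holonomy of an $su$-path from $x_1$ to $x_j$. It is isotopic to the identity through the holonomies of the initial subpaths, so it has a lift at bounded distance from the identity. The function $\xi_j=Z^{(j)}_j\circ g_j$ is constant along $H_{x_1}$-paths. By Lemma \ref{coord}(a),
$$|\xi_j-Z^{(1)}_j|\le Ce^{-\chi_j(t)}.$$
Let $j>1$ and let $\gamma$ be an $H_{x_1}$-path. Then $P_1^{-n}\gamma$ is also an $H_{x_1}$-path, and $\chi_j(t)\to+\infty$ uniformly on it. So the oscillation of $Z^{(1)}_j$ on $P_1^{-n}\gamma$ tends to $0$. This oscillation equals the one on $\gamma$. Hence all coordinates of $Z^{(1)}$ are constant along $H_{x_1}$-paths, and $H_{x_1}$ is ergodic by Proposition \ref{rigid}.

Now let $A\subset X\times Y$ be measurable and saturated by both strong foliations of $G$. A neighborhood of $L_x$ projects to $L_x$, first along $W^u$ to the center-stable leaf of $L_x$, and then along $W^s$. In this neighborhood, $A$ is the preimage of $A\cap L_x$. The foliation $W^u$ is absolutely continuous, and $W^s$ is $C^1$ inside center-stable leaves \cite{PSW97}. So $A\cap L_x$ is measurable, and it is null or conull in $L_x$ exactly when $A$ is so near $L_x$.

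The set $A\cap L_{x_j}$ is $H_{x_j}$-invariant, so by the claim it is null or conull for some $j$. Holonomies are $C^1$ diffeomorphisms that preserve $A$, and they join $L_{x_j}$ to every other center leaf. Thus $A$ is null or conull, and $G$ is essentially accessible. If $G$ preserves volume, it has the $K$-property by Theorem \ref{BW}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{s5}

Let $\mu_t$ be the normalized Lebesgue measure on the torus $\{t\}\times\R^{k+1}/\Gamma\subset Y$. The normalized volume of $Y$ is the average of these measures.

\begin{lemma}\label{mix}
There are $C,c>0$ such that, for all $t,b$ and all Lipschitz functions $\phi,\psi$ on $Y$,
$$|\mu_t(\phi\cdot\psi\circ\rho_b)-\mu_t(\phi)\mu_{t+b}(\psi)|\le Ce^{-c|b|}\Lip(\phi)\Lip(\psi).$$
\end{lemma}

\begin{proof}
The dual lattice of $\Gamma$ is a fractional ideal, so its nonzero elements satisfy $|\prod\xi_i|\ge c$. Put $|\xi|_t=|e^{-\chi(t)}\xi|$. Then $|\xi|_t\ge c$, and every coordinate of $e^{-\chi(t)}\xi$ has modulus at least $c|\xi|_t^{-k}$. Some $i$ satisfies $-\chi_i(b)\ge c|b|$, so $|\xi|_t^k|\xi|_{t+b}\ge ce^{c|b|}$. Hence $|\xi|_t|\xi|_{t+b}\ge c'e^{c'|b|}$. Now expand in Fourier series and apply the Cauchy--Schwarz inequality, using $\sum_\xi|\xi|_t^2|\hat\phi(\xi)|^2\le\Lip(\phi)^2$ and the same bound for $\psi$.
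\end{proof}

Fix $\eps>0$ much smaller than the injectivity radius of $Y$. Let $n_0$ be a large integer, and put
$$n_{l+1}=n_l\lceil n_l^{1/2}\rceil,\qquad\eta_l=2^{-l-3},\qquad\delta_l=\tfrac14+2\eta_l,\qquad r_l=\exp(-n_l^{0.65}).$$
A \emph{walk} of length $n_l$ is a continuous map $a\colon[0,n_l]\to\R^k$ with $a(0)=0$. For $j\le l$, its \emph{$j$-blocks} are the intervals $[in_j,(i+1)n_j]$ in $[0,n_l]$. A $j$-block $I$ is \emph{regular} if $\diam a(I)\le n_j^{0.6}$ and the following holds.
\begin{itemize}
\item If $j=0$, then $\diam a(I)\ge n_0^{0.4}$.
\item If $j\ge1$, consider the values of $a$ at the left endpoints of the $(j-1)$-blocks in $I$. Every closed ball of radius $n_{j-1}^{0.7}$ contains less than a fraction $\eta_{j-1}$ of them.
\end{itemize}
Let $\irr(a)$ be the sum over $j\le l$ of the fraction of $j$-blocks that are not regular.

Given $y,y'\in Y$ and walks $a,a'$ of length $n_l$, call a $0$-block \emph{unmatched} if $d(\rho_{a(s)}y,\rho_{a'(s)}y')\ge\eps\delta_l$ for some $s$ in it. The \emph{cost} is $\irr(a)+\irr(a')$ plus the fraction of unmatched $0$-blocks. Let $B_l(y')$ be the open set of those $y$ for which some pair of walks has cost less than $\delta_l$. Put $p_l=\sup_{t,y'}\mu_t(B_l(y'))$.

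\begin{lemma}\label{kalikow}
If $n_0$ is large, then $p_l\le n_l^{-20k}$ for all $l$.
\end{lemma}

\begin{proof}
Let $y\in B_0(y')$. The only block is regular and matched. So there are lifts $(t,z)$ of $y$ and $(t',z')$ of $y'$ that stay $\eps$-close along the two walks. Hence $|z_i-z_i'|\le Ce^{-\chi_i(t+a(s))}$ for all $i$ and $s$. By regularity, $\chi_i(a(s))\ge cn_0^{0.4}$ for some $i$ and $s$. Thus $y$ lies in one of $k+1$ slabs of width $Ce^{-cn_0^{0.4}}$ in the $\eps$-ball about $y'$. This proves the case $l=0$.

Let $y\in B_{l+1}(y')$, with walks $a,a'$. The cost is less than $1$, so the whole interval is regular for both walks. Compute the cost of each $l$-block using the threshold $\eps\delta_{l+1}$. The average is less than $\delta_{l+1}$. So the fraction of $l$-blocks with cost less than $\delta_l$ is at least $1-\delta_{l+1}/\delta_l\ge\eta_l$. By regularity, two of these blocks have left endpoints $s_1,s_2$ with $|a(s_1)-a(s_2)|>n_l^{0.7}$.

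Round $a(s_i)$ and $a'(s_i)$ to points $b_i,b_i'\in n_l^{-1}\Z^k$. There are at most $n_l^{8k}$ possible quadruples. The two chosen blocks are regular, so replacing $\rho_{b_i}y$ by a point within $r_l$ of it changes distances along the block by at most $r_le^{Cn_l^{0.6}}$. Together with the rounding, the total change is less than $\eps\eta_l=\eps(\delta_l-\delta_{l+1})$. Hence the $r_l$-ball about $\rho_{b_i}y$ lies in $U_i=B_l(\rho_{b_i'}y')$, for $i=1,2$.

The functions $\phi_i=\min\{1,d(\cdot,U_i^c)/r_l\}$ vanish outside $U_i$ and equal $1$ at $\rho_{b_i}y$. Applying Lemma \ref{mix} to them, we get
$$p_{l+1}\le n_l^{8k}\big(p_l^2+Cr_l^{-2}e^{-cn_l^{0.7}/2}\big)\le2n_l^{-32k}\le n_{l+1}^{-20k}.\qedhere$$
\end{proof}

Let $E\subset X\times Y$ have positive volume. Let $\mathbb P$ be the normalized volume on $E$, let $F_E$ be the first return map, and let $R_i$ be the $i$th return time. For $w=(x,y)\in E$, put $a_w(i)=S_{R_i(w)}\tau(x)$, and interpolate linearly between integers.

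\begin{lemma}\label{regular}
If $n_0$ is large, depending on $E$, then for every $l$
$$\mathbb P\big\{w:\irr(a_w|_{[0,n_l]})\le\tfrac1{20}\big\}\ge\tfrac9{10}.$$
\end{lemma}

\begin{proof}
By stationarity and Markov's inequality, it suffices to show that the first $j$-block fails to be regular with probability $O(4^jn_j^{-0.01})$. Put $n=n_j$ and $N=\lfloor n^{1.01}\rfloor$. By Kac's lemma, $R_n\le N$ outside a set of probability $O(n^{-0.01})$. By the moment bounds in \eqref{BE}, outside a set of probability $O(n^{-1})$,
$$|S_i\tau-S_{i'}\tau|\le\max(|i-i'|,n^{1/2})^{0.55}\qquad\text{for all }i,i'\le N.$$
Assume both estimates. They give $\diam a_w([0,n])\le n^{0.6}$.

By \eqref{BE}, for $r\ge1$ the expected number of pairs $i,i'\le N$ with $|S_i\tau-S_{i'}\tau|\le r$ is $O(rN^{3/2})$. If $j=0$ and the diameter is less than $n^{0.4}$, there are at least $n^2$ such pairs with $r=n^{0.4}$. This has probability $O(n^{-0.08})$.

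Let $j\ge1$, and suppose that a fraction at least $\eta_{j-1}$ of the $(j-1)$-blocks start in one ball of radius $n_{j-1}^{0.7}$. Each of these blocks lasts at least $n_{j-1}$ iterates of $F$. Take the first $n_{j-1}$ iterates of each. This gives at least $(\eta_{j-1}n)^2$ pairs with $r=4n_{j-1}^{0.7}\le4n^{7/15}$. The probability of this event is $O(\eta_{j-1}^{-2}n^{7/15-0.485})=O(4^jn^{-0.01})$.
\end{proof}

The last step uses the Bernoulli property through concentration of measure, as in \cite{MS94}.

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $F_E$ is Bernoulli. Its entropy is finite, so we may identify it with the shift of an i.i.d.\ process with a finite alphabet. Fix $n_0$ as in Lemmas \ref{kalikow} and \ref{regular}, and put $\sigma=1/(20n_0)$. Define $\Theta\colon E\to C([0,1],Y)$ by $\Theta(w)(s)=\rho_{a_w(s)}y$, where $w=(x,y)$. Then $\Theta(F_E^iw)(s)=\rho_{a_w(i+s)}y$.

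Choose a map $\Theta'$ that depends only on the i.i.d.\ coordinates in some window $[-L,L]$, and that is within $\eps/16$ of $\Theta$ outside a set of probability less than $\sigma/4$. Let $E_n$ be the set of points that visit this exceptional set at fewer than $\sigma n/3$ of the times $i<n$. By the ergodic theorem, $\mathbb P(E_n)\to1$.

Take $n=n_l$ with $l$ large, and let $E'$ be the intersection of $E_n$ with the set in Lemma \ref{regular}. Partition $Y$ into $e^{o(n)}$ sets of diameter at most $r_l$. For one of them, say $Y'$, the set $A=E'\cap(X\times Y')$ has probability $e^{-o(n)}$. Fix $y'\in Y'$.

By the bounded differences inequality, with probability $1-o(1)$ a point $w$ differs from some $w'\in A$ in at most $\sigma n/(6L+3)$ of the coordinates in $[-L,n+L]$. Suppose that such a point $w=(x,y)$ also lies in $E'$. Then $\Theta(F_E^iw)$ and $\Theta(F_E^iw')$ are $\eps/8$-close for all but $\sigma n$ of the times $i<n$. The walk $a_{w'}$ has diameter at most $n^{0.6}$ on $[0,n]$. So replacing the fiber coordinate of $w'$ by $y'$ changes these distances by $o(1)$.

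It follows that the cost of $y,y',a_w,a_{w'}$ is at most $3/20<\delta_l$, and so $y\in B_l(y')$. This holds with probability at least $\frac9{10}-o(1)$. Hence $p_l\ge\frac12\vol(E)$ for all large $l$, which contradicts Lemma \ref{kalikow}.
\end{proof}

\section{Proof of Proposition \ref{rank1}}\label{s6}

We perturb the flow so that volume becomes dissipative, a phenomenon that goes back to Gurevich and Oseledets \cite{GO73}. Zero drift allows us to compensate for this in the base.

\begin{proof}[Proof of Proposition \ref{rank1}]
Let $U$ generate $\varphi$. Choose a vector field $U'$ that is $C^\infty$ close to $U$, agrees with $U$ on some periodic orbit, and has positive divergence along that orbit. Its flow $\varphi'$ is a transitive Anosov flow. Since $\tau$ has mean zero, there is a smooth vector field $U_0$ on $X$ with $\dv U_0=\tau$. The vector field
$$W(x,y)=\tau(x)U'(y)-(\dv U')(y)\,U_0(x)$$
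is divergence free and $C^\infty$ close to $\tau U$. Let $G$ be its time-one map followed by $f\times\id$. Then $G$ preserves volume, is $C^\infty$ close to the given skew product, and preserves every set $X\times(\varphi'\text{-orbit})$. It remains to find a measurable function that is constant on $\varphi'$-orbits and is not almost everywhere constant.

Let $j^u$ and $j^s$ be the infinitesimal logarithmic Jacobians of $\varphi'$ along $E^u$ and $E^s$. Both $-j^u$ and $j^s$ have pressure zero, and almost every point is forward generic for the equilibrium state $\mu^+$ of $-j^u$ \cite{BR75}. The sum $j^u+j^s$ is cohomologous to $\dv U'$, which has a nonzero integral over the chosen orbit. So the two equilibrium states are different, and
$$\int\dv U'\,d\mu^+=h(\mu^+)+\int j^s\,d\mu^+<0.$$
Hence, for almost every $y$, the Jacobian of $\varphi'_s$ at $y$ tends to $0$ as $s\to+\infty$. By symmetry, the same holds as $s\to-\infty$.

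Let $s(y)$ be the first time at which this Jacobian is maximal. By the chain rule, the measurable map $y\mapsto\varphi'_{s(y)}y$ is constant on orbits. It is not almost everywhere constant, because a single orbit has volume zero. Thus $G$ is not ergodic.
\end{proof}

\end{document}
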